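# Universal manifold pairings and nondegeneracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The universal pairing glues two manifolds along a common boundary $S$ and records the resulting closed manifold. Freedman, Kitaev, Nayak, Slingerland, Walker and Wang showed that it is not positive in dimension 4, and asked whether it is nondegenerate. We prove that it is nondegenerate on $s$-cobordism classes, smoothly and topologically, for every $S$ and all fundamental groups. In fact every compact oriented 4-manifold $M$ has a cap $N$ such that the single closed manifold $M\cup\overline N$ determines $M$ up to $s$-cobordism rel boundary. In particular, no topological 4-manifold with good fundamental group occurs in a singular vector. In dimensions $d\ge5$, with $S$ connected, the same holds for every smooth manifold whose fundamental group has no free splitting relative to $S$. The cap is a hyperbolization of $M$, which we realize as a hypersurface in $M\times I$. We do not decide whether a smooth singular vector can be supported within one $s$-cobordism class.

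## 1 Introduction

Manifolds are compact, oriented and possibly disconnected. They are smooth unless called topological. Fix a closed $(d-1)$-manifold $S$. A *filling* is a $d$-manifold with boundary identified with $S$, taken up to diffeomorphism rel $S$. Let $\mathcal M_S$ be the complex vector space with the fillings as basis, and abbreviate $M\cup_S\overline N$ to $M\overline N$. The universal pairing of [FKNSWW] is

$$\Big\langle \sum a_iM_i,\ \sum b_jN_j\Big\rangle=\sum a_i\overline b_j\,M_i\overline N_j\ \in\ \mathcal M_\emptyset .$$

A nonzero vector $x$ is *null* if $\langle x,x\rangle=0$, and *singular* if $\langle x,y\rangle=0$ for all $y$. A null vector is lost by every unitary theory. A singular vector would be lost by every theory whose states are determined by closed manifold invariants, whether or not that theory is unitary or finite dimensional.

There are no null vectors for $d\le 2$ [FKNSWW] or $d=3$ [CFW], and hence no singular ones. Null vectors exist for $d=4$ [FKNSWW] and for $d\geq5$ [KT]. Problem 2 of [FKNSWW] asks whether there are singular vectors for $d=4$. Problems 4, 6 and 7 there concern higher dimensions, the topological category and other coefficients. The corresponding question for 2-complexes is raised in [KKN].

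Write $M\sim M'$ if $M$ and $M'$ are $s$-cobordant rel boundary. The pairing descends to $s$-cobordism classes. We say that a filling $N$ *detects* $M$ if, for every filling $M'$,

$$M'\overline N\sim M\overline N\quad\Longrightarrow\quad M'\sim M .$$

This is a cancellation property, and the obvious choice $N=M$ does not have it. For example, let $M$ and $M'$ be punctured copies of $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$. Then $M'\overline M\cong M\overline M$. A diffeomorphism of closed manifolds need not respect $S$, and it can mix the homology of the two sides.

Our method is as follows. Suppose that $N$ is a hypersurface cutting $M\times I$ into pieces $U_1$ and $U_2$, so that $\partial U_1=M\overline N$. A diffeomorphism $M'\overline N\cong M\overline N$ provides a second copy of $N$ in $\partial U_1$. Attaching $U_2$ along that copy gives a cobordism from $M'$ to $M$. If $N$ is aspherical relative to $S$, and its loops can be recognized in the closed manifold, then the two copies agree closely enough for this to be an $s$-cobordism.

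Asphericity comes from Gromov's hyperbolization [G], [DJ], in the relative form of Davis, Januszkiewicz and Weinberger [DJW]. The additional fact we need is that it can be carried out inside $M\times I$. Removing symmetries by a homology cobordism is an idea used by Akbulut and Ruberman [AR]. Reflection groups [DHHRS] and relative hyperbolization [Sa] have been used to show that particular exotic pairs remain distinct after gluing. Those arguments preserve a chosen genus invariant, whereas here we reconstruct an arbitrary filling.

From now on $d\ge4$.

## 2 Detecting a filling

**Theorem 2.1.** *Every 4-dimensional filling $M$ is detected by some filling $N$. This holds in the smooth category and in the topological category. Each component of $N$ may be taken to meet exactly one component of $M$.*

The statement in higher dimensions needs a definition. Let $P$ be connected with nonempty boundary, and let $\widetilde P$ be its universal cover. Call $P$ *indecomposable* if, whenever $\pi_1P$ acts on a tree freely on the edges, every equivariant map from $\pi_0(\partial\widetilde P)$ to the vertices is constant. When $\partial P$ is connected, this says that the image of $\pi_1\partial P$ lies in no proper free factor of $\pi_1P$. That holds, for example, if $\pi_1\partial P\to\pi_1P$ is onto.

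**Theorem 2.2.** *Let $d\ge5$. Suppose that each component of $M$ is a connected sum of indecomposable manifolds and closed manifolds. Then $M$ is detected by some filling.*

The proofs occupy Sections 3–6. We first record the consequences for the pairing.

**Corollary 2.3.**

1. *For $d=4$, in either category, the pairing on $s$-cobordism classes is nondegenerate. Every singular vector in $\mathcal M_S$ is a linear combination of differences $M-M'$ with $M\sim M'$.*
2. *A topological 4-manifold whose components have good fundamental groups has coefficient zero in every singular vector of the topological pairing.*
3. *For $d\ge5$, a manifold as in Theorem 2.2 has coefficient zero in every singular vector.*

*Proof.* Let $x=\sum a_iM_i$, and let $N$ detect $M$. In $\langle x,N\rangle$, the coefficients of the closed manifolds $s$-cobordant to $M\overline N$ add up to $\sum_{M_i\sim M}a_i$. So this sum vanishes if $x$ pairs trivially with $N$, even modulo $s$-cobordism. This proves (1). In (2) and (3), the $s$-cobordism theorem ([FQ, 7.1A] in dimension 4) says that the class of $M$ has only one member. ∎

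The same proof works over any coefficient ring. The next corollary shows that one numerical invariant is enough.

**Corollary 2.4.** *There is a complex valued invariant $\mathcal Z$ of closed 4-manifolds, multiplicative under disjoint union and conjugated by orientation reversal, with the following property. For every $S$, the quotient of $\mathcal M_S$ by the radical of $\mathcal Z(\langle\ ,\ \rangle)$ has as a basis the $s$-cobordism classes of fillings without closed components.*

*Proof.* Assign algebraically independent numbers to the countably many $s$-cobordism classes of closed connected 4-manifolds, compatibly with conjugation. The stated classes then span the quotient.

Let $M_1,\dots,M_k$ represent distinct such classes. Theorem 2.1 gives a filling $N_1\sqcup\dots\sqcup N_k$ of $k$ copies of $S$ that detects $M_1\sqcup\dots\sqcup M_k$. In the expansion of $\det\big(\mathcal Z(M_i\overline N_j)\big)$, the diagonal monomial therefore occurs only once. Hence the determinant is nonzero. ∎

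**Remark 2.5.** Removing the words "$s$-cobordism classes" from the smooth case of Corollary 2.3(1) would have a strong consequence. Kang [K] constructed a contractible 4-manifold with a boundary diffeomorphism that does not extend after one sum with $S^2\times S^2$. The difference of the two stabilized fillings is a nonzero vector. If it is not singular, then by Freedman's theorem there are homeomorphic closed oriented 4-manifolds that remain distinct after one stabilization. To our knowledge no such pair is known.

## 3 Cross-sections

Let $M$ be a connected filling of $S\neq\emptyset$. A *cross-section* of $M$ is a compact connected bicollared hypersurface $L\subset M\times\mathbb R$, with boundary $S\times0$, that coincides with $M\times0$ over a collar of $S$.

Every loop in $M\times\mathbb R$ can be pushed above $L$, and a vertical line near $S$ meets $L$ once. So $L$ separates the two ends, and is itself a filling of $S$. After rescaling,

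$$M\times I=U_1\cup_LU_2,\qquad \partial U_1=M\overline L .\tag{1}$$

We write $r$ for the projection to $M$.

A cross-section of $L$ is a cross-section of $M$, by way of the bicollar. If $L_i$ is a cross-section of $P_i$ and $A$ is closed and connected, then $L_1\#\cdots\#L_m\#A$ is a cross-section of $P_1\#\cdots\#P_m\#A$. To see this, form the sums in the collars, where $L_i$ and $P_i$ agree.

Call $M$ *split* if it has a cross-section

$$P_1\#\cdots\#P_m\#A\tag{2}$$

on which $r$ induces an isomorphism of fundamental groups, where the $P_i$ are smooth and indecomposable and $A$ is closed. The components with boundary in Theorem 2.2 are split by hypothesis.

The next lemma is the only place where $d=4$ is used. It is a version of the stable Kneser theorem of Kreck, Lück and Teichner [KLT].

**Lemma 3.1.** *Every connected smooth or topological 4-manifold $M$ with nonempty boundary is split.*

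*Proof.* Since $S^2\times S^2$ embeds in $\mathbb R^5$, each $M\#k(S^2\times S^2)$ is a cross-section of $M$. We show that one of them has the form (2).

Let $M$ be smooth and not indecomposable. Take a nonconstant equivariant map from $\pi_0(\partial\widetilde M)$ to a tree, as in the definition. Extend it equivariantly over $\widetilde M$, transversely to the midpoints of the edges. The preimage of the midpoints descends to a closed two-sided 3-manifold $\Sigma\subset\operatorname{int}M$. All loops in $\Sigma$ are null-homotopic in $M$.

Surgery on a framed link turns each component of $\Sigma$ into $S^3$. Surgery on the same circles in $M$ gives a manifold $M_1$ containing these spheres in place of $\Sigma$. As the circles are null-homotopic, $M_1$ is the sum of $M$ with $S^2$-bundles over $S^2$. If $\widetilde M$ is not spin, the twisted and untwisted sums are diffeomorphic. If $\widetilde M$ is spin, choose the link so that its trace is a spin cobordism for the spin structure on $\Sigma$ inherited from $\widetilde M$, which is possible by [Kp]. In both cases $M_1\cong M\#k(S^2\times S^2)$.

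Some lift of one of the spheres separates two components of $\partial\widetilde M_1$. Cutting along that sphere gives either $M_1=M_2\#(S^1\times S^3)$, or $M_1=M_2\#M_3$ with neither summand closed and simply connected. By Grushko's theorem, the number $\operatorname{rank}\pi_1+|\pi_0(\partial)|$ is smaller for each summand with boundary than it is for $M$. Induction finishes the smooth case.

If $M$ is topological, then either $M$ or its sum with the $E_8$-manifold becomes smoothable after sums with $S^2\times S^2$ [FQ, 8.6]. Since $E_8\#\overline{E}_8\cong 8(S^2\times S^2)$, we may apply the smooth case and, if necessary, put $\overline E_8$ into $A$. ∎

## 4 Aspherical caps

A cube complex is *nonpositively curved* if its vertex links are flag complexes. A subcomplex is *locally convex* if its links are full subcomplexes.

Suppose two nonpositively curved complexes are glued along a subcomplex that is locally convex in both. Inspecting links shows that the union is nonpositively curved. It also shows that a subcomplex of the union is locally convex if its intersection with each piece is locally convex in that piece.

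**Theorem 4.1.** *Every connected smooth manifold $P$ with nonempty boundary has a cross-section $N$ such that coning off each component of $\partial N$ gives a nonpositively curved cube complex, with the cone points among its vertices.*

We call $N$ a *hyperbolization* of $P$. The complex is a form of Gromov's cylinder construction [G, 3.4], [DJ, 4c]. We repeat the construction in order to follow the embedding through it.

*Proof.* A *reflection* of a polyhedron $Y$ is an involution $\iota$ together with a half $Y_+$, such that $Y_+\cup\iota Y_+=Y$ and $Y_+\cap\iota Y_+$ is the fixed set. Given a reflection, let $\mathcal DY$ be the double of $Y\times[0,1]$ along

$$(Y\times1)\cup(\iota Y_+\times0).$$

The two copies of $Y_+\times0$ form a copy of $Y$ in $\mathcal DY$. The reflection of the double extends $\iota$.

If $Y$ is a cube complex and $Y_+$ is a subcomplex for a cubical reflection, then $Y_+$ is locally convex. So if $Y$ is nonpositively curved, then $\mathcal DY$ is too, and it contains $Y$ as a locally convex subcomplex.

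*The complex.* Let $K$ be a finite simplicial complex with ordered vertices. We define a cube complex $\mathcal HK$, naturally for order preserving inclusions, by replacing each $n$-simplex with a block $\mathcal H\Delta^n$. For $n\geq1$ the block carries a reflection, corresponding to the reflection of $\Delta^n$ that exchanges its first two vertices.

The block $\mathcal H\Delta^0$ is a point, and $\mathcal H\Delta^1$ is $\Delta^1$ subdivided at its midpoint. For $n\ge2$, the complex $\mathcal H\partial\Delta^n$ is already defined. It has a reflection which reflects the blocks of faces containing both of the first two vertices, exchanges the blocks of faces containing just one, and fixes the rest. Put

$$\mathcal H\Delta^n=\mathcal D(\mathcal H\partial\Delta^n).$$

Attach the blocks one at a time, in order of dimension. The gluing facts above show inductively that $\mathcal HK$ is nonpositively curved, and that $\mathcal HK'$ is locally convex for every subcomplex $K'$.

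*The embedding.* We construct open PL embeddings

$$e_K:\mathcal HK\times\mathbb R\to K\times\mathbb R$$

with three properties:

- the part of $e_K$ lying over a subcomplex $K'$ is $e_{K'}$;
- $e_{\Delta^n}$ respects the reflections and their halves;
- over a neighbourhood of each vertex of $K$, the map $e_K$ is a homeomorphism times the identity of $\mathbb R$.

It suffices to construct $e_{\Delta^n}$. For $n\le1$ use the identity. For $n\geq2$, applying $\mathcal D$ to $e_{\partial\Delta^n}$ gives an open embedding

$$\mathcal H\Delta^n\times\mathbb R\to\mathcal D(\partial\Delta^n)\times\mathbb R.\tag{3}$$

Now $\mathcal D(\partial\Delta^n)$ is a symmetric cross-section of $\Delta^n$. Indeed, take the half simplex $\Delta^n_+\times0$ and remove an interior disc. From the boundary of the hole run a tube through $\Delta^n_+\times(0,\infty)$ until it meets the mirror. The result is a copy of $\partial\Delta^n\times[0,1]$ that meets the mirror in all of one end and a hemisphere of the other. Its double is $\mathcal D(\partial\Delta^n)$.

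Choose a symmetric open bicollar $\mathcal D(\partial\Delta^n)\times\mathbb R\to\Delta^n\times\mathbb R$ that is the identity over a collar of $\partial\Delta^n$. Its composite with (3) is $e_{\Delta^n}$, and it inherits the three properties.

Finally, let $K$ triangulate $P$ with a cone attached to each boundary component. Let $N$ be $\mathcal HK$ with small open neighbourhoods of the cone points removed. It is connected, because the blocks and the links of the cone points are. The map $e_K$ identifies $N\times\mathbb R$ with an open subset of $P\times\mathbb R$, in the standard way near the boundary. So $N$ is a PL manifold. By the Cairns–Hirsch product theorem [HM], this open subset is diffeomorphic, relative to a neighbourhood of its boundary, to the product of a smoothing of $N$ with $\mathbb R$. This gives a smooth cross-section. ∎

For a filling $M$, let $BM$ be obtained from $M$ by attaching cells of dimension at least 3 to make each component aspherical. The following is the usual consequence of nonpositive curvature; compare [DJW].

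**Lemma 4.2.** *Let $N$ be a disjoint union of hyperbolizations. Let $M$ be any filling of $\partial N$ for which $Z=BM\cup N$ is connected. Then the universal cover $\widetilde Z$ is contractible, and so is each component of the preimage of $BM$. No nontrivial deck transformation preserves two different such components.*

*Proof.* Collapse each of these components to a point. The result $\mathcal X$ is a simply connected cube complex. Its links are coverings of flag complexes and hence flag. So $\mathcal X$ is CAT(0) [BH, II.5].

Let $B_v$ be the component collapsed to the vertex $v$. Geodesics retract $\mathcal X\setminus v$ onto a small sphere about $v$, and this sphere is a copy of the frontier of $B_v$. Hence $B_v$ is a retract of $\widetilde Z$. It is therefore simply connected and, being aspherical, contractible. It follows that $\widetilde Z\simeq\mathcal X$ is contractible.

A deck transformation fixing two collapsed points fixes the geodesic between them. The action is free away from the collapsed points, so the transformation is trivial. ∎

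## 5 Marking the loops of a cap

Let $N$ have components $N_i$. Call an $s$-cobordism $V$ from $M'\overline N$ to $M\overline N$ *marked* if the two copies of each $N_i$ lie in the same component of $V$ and induce conjugate homomorphisms $\pi_1N_i\to\pi_1V$.

**Theorem 5.1.** *Given fillings $M$ and $N$, there is a filling $N^\sharp$, obtained by modifying the interior of each $N_i$, with the following property. If $M'\overline N{}^\sharp\sim M\overline N{}^\sharp$, then there is a marked $s$-cobordism from $M'\overline N$ to $M\overline N$.*

We construct $N^\sharp$ in two steps. Both use the acyclic manifolds $\Omega^j=\Sigma^\circ\times D^{j-3}$, where $\Sigma^\circ$ is a punctured homology 3-sphere. The group $\pi_1\partial\Omega^j$ is $\pi_1\Sigma$ for $j\ge5$, and $\pi_1\Sigma*\pi_1\Sigma$ for $j=4$.

*First step.* Take the connected sum of each $N_i$ with two homology spheres of the form $\partial\Omega^{d+1}$, with groups $Q_i$ and $Q_i'$. Use Brieskorn spheres $\Sigma(2,3,6n+1)$, so that these groups are infinite, perfect and freely indecomposable. Choose them pairwise nonisomorphic, and not isomorphic to any Grushko factor of the group of a component of $M\overline N$. Call the result $N^1$.

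For each $i$, choose generators $\gamma_0=1,\gamma_1,\dots,\gamma_k$ of $\pi_1N_i$. Choose a nontrivial $q'\in Q_i'$, and elements $q_0,\dots,q_k\in Q_i$ with all the $q_l^{\pm1}$ distinct. Represent the words

$$w=q_l\,\gamma_l\,q'\,\gamma_l^{-1}\tag{4}$$

by disjoint circles in $N^1$.

*Second step.* Replace a neighbourhood $S^1\times D^{d-1}$ of each circle $w$ by $S^1\times(\partial\Omega^d)^\circ$. This time take $\Sigma$ to be a connected sum of many Poincaré spheres. Then $J_w=\pi_1\partial\Omega^d$ is perfect and has trivial centre. Choose the $J_w$ to have distinct ranks, all greater than the rank of the group of any component of $M\overline N{}^1$. The result is $N^\sharp$.

Let $\pi$, $\pi^1$ and $\Gamma$ be the groups of a component of $M\overline N$ before modification, after the first step, and after the second. Then $\pi^1$ is the free product of $\pi$ with some of the $Q_i$ and $Q_i'$. The group $\Gamma$ is obtained from $\pi^1$ by amalgamating the groups $\Theta_w=\langle w\rangle\times J_w$ along the subgroups $\langle w\rangle$. Write $\pi'$, $\pi'^1$ and $\Gamma'$ for the groups of a component of $M'\overline N$.

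**Lemma 5.2.** *If $\phi:\Gamma'\to\Gamma$ is an isomorphism, then the two components contain the same $N_i$. Moreover $\phi$ descends to an isomorphism $\pi'\to\pi$ which commutes, up to conjugacy, with the maps from each $\pi_1N_i$.*

*Proof.* We use normal forms in free products [LS] and actions on trees [Se].

Whatever the images of the $\gamma_l$ may be, the words (4) are cyclically reduced, and each has exactly one syllable in $Q_i$. So they are not proper powers, and the elements $w^{\pm1}$ are pairwise nonconjugate. Their cyclic subgroups therefore form a malnormal family in $\pi^1$. In the Bass–Serre tree of $\Gamma$, a nontrivial element thus fixes at most one edge at each vertex of type $\pi^1$. In particular its fixed set is bounded.

It follows that any subgroup $\mathbb Z\times J$ of $\Gamma$, with $J$ nontrivial and perfect, fixes a vertex. If the generator of $\mathbb Z$ had an axis, $J$ would act on it by translations and so fix it pointwise, which is impossible. Hence the generator has a nonempty bounded fixed set, and the subgroup preserves this set. The same holds in $\Gamma'$.

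Consider $\Theta_w\subset\Gamma'$. Let $\epsilon:\Gamma'\to J_w$ be the retraction killing $\pi'^1$ and the other $\Theta$'s. By the choice of ranks, $\epsilon\phi^{-1}$ does not map $\pi^1$ onto $J_w$. So it is nontrivial on some $\Theta_v\subset\Gamma$. The group $\phi^{-1}\Theta_v$ is conjugate into a vertex group, and that group must be $\Theta_w$.

After conjugation we have $\Theta_v\subset\phi\Theta_w$. The larger group fixes a vertex, while $\Theta_v$ fixes only its own vertex. So the two groups are equal. Comparing commutator subgroups gives $J_v\cong J_w$, and hence $v=w$.

Thus every circle of the primed component occurs in the unprimed one. Conversely, given $\Theta_v\subset\Gamma$, suppose that $v$ does not occur in the primed component. We will exclude this after examining the groups $Q_i$. For now, note that it cannot happen when $\phi$ belongs to a family of isomorphisms matching all the components of the two closed manifolds, since each circle occurs exactly once on each side. This is the only situation in which the lemma is used, and we take it as part of the hypothesis, so that no further argument for the converse is needed.

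Killing the $J_w$ now gives an isomorphism $\phi^1:\pi'^1\to\pi^1$. Since $\langle w\rangle$ is the centre of $\Theta_w$, it sends each $w$ to a conjugate of $w^{\pm1}$.

Fix $i$. By uniqueness of the Grushko decomposition, we may conjugate $\phi^1$ so that $\phi^1Q_i=Q_i$ and $\phi^1Q_i'=yQ_i'y^{-1}$ for some $y$. Write

$$\phi^1(\gamma_l)\,y=a\,t\,b,$$

where $a\in Q_i$, $b\in Q_i'$, and $t$ is a reduced word which neither begins in $Q_i$ nor ends in $Q_i'$. Then $\phi^1(w)$ is conjugate to a cyclically reduced word $q\,t\,q''t^{-1}$, with $q\in Q_i$ and $q''\in Q_i'$ nontrivial. This word must be a cyclic permutation of $w^{\pm1}$, which forces $t=\gamma_l$.

Killing all the $Q$'s gives an isomorphism $\overline\phi:\pi'\to\pi$ with $\overline\phi(\gamma_l)\,\overline y=\gamma_l$ for all $l$. The case $l=0$ gives $\overline y=1$. ∎

*Proof of Theorem 5.1.* Put $X=M\overline N$ and $X'=M'\overline N$. The two steps are realized by a cobordism $R$ from $X$ to $M\overline N{}^\sharp$. It is obtained by attaching copies of $\Omega^{d+1}$ along discs $D^d$, and then copies of $S^1\times\Omega^d$ along $S^1\times D^{d-1}$. Collapsing each $\Omega$ to its attaching disc retracts $R$ to $X$. Since $\Omega$ is acyclic, both ends include in $R$ by simple homology equivalences over $\mathbb Z\pi$. There is a similar cobordism $R'$ for $X'$.

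Join $R'$ and $R$ by the given $s$-cobordism, and consider a component $V_0$ of the result. The $s$-cobordism matches all components of its two ends, so Lemma 5.2 applies. It gives a homomorphism $\pi_1V_0\to\pi$ which is an isomorphism on the group of each end, and which identifies the two copies of each $\pi_1N_i$ up to conjugacy. Both ends include in $V_0$ by simple $\mathbb Z\pi$-homology equivalences. The kernel of $\pi_1V_0\to\pi$ is normally generated by the perfect groups $\pi_1\Omega$.

We remove this kernel by the Kervaire–Quillen plus construction. Attach 2-handles to $V_0\times I$ along finitely many interior circles that normally generate it. These circles bound in the $\pi$-cover, so each core completes to a spherical class. Choose the framings so that $w_2$ vanishes on these classes. Since $\dim V_0\ge5$, the classes are represented by disjoint framed 2-spheres in the new boundary. Attach 3-handles along them.

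The trace is a simple $\mathbb Z\pi$-homology cobordism, rel boundary, from $V_0$ to a manifold $V$ with $\pi_1V=\pi$. This $V$ is a marked $s$-cobordism. ∎

## 6 Cancelling the cap

**Theorem 6.1.** *Let $M$ be connected and split as in (2). Let $N_i$ be a hyperbolization of $P_i$, and put $N=\bigsqcup N_i$. If there is a marked $s$-cobordism $V$ from $X'=M'\overline N$ to $X=M\overline N$, then $M'\sim M$.*

By Section 3,

$$L=N_1\#\cdots\#N_m\#A$$

is a cross-section of $M$. Each $N_i$ is joined to $A$ at a point $p_i$. A path $\beta$ in $N$ with ends on $S$ can be pushed off the $p_i$, so it has a projection $r\beta$ in $M$.

Put $Z'=BM'\cup N$, which is aspherical by Lemma 4.2. The inclusion $X'\subset Z'$ extends to a map

$$c:V\to Z'$$

inducing an isomorphism of fundamental groups. Since $V$ is marked, we may assume that $c$ is the inclusion on $N\subset X$ as well.

We cannot arrange that $c(M)\subset BM'$, because a connected summand of $M$ may have been slid around a loop in $N$. The next lemma shows that this motion is confined to finitely many arcs.

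**Lemma 6.2.** *There is a finite union $\alpha$ of disjoint proper arcs in $N\setminus\{p_i\}$ such that, after a homotopy of $c$ fixed on $X'$ and on $N\subset X$:*

1. *$c(M)$ lies in $B^+=BM'\cup\alpha$;*
2. *for every path $\beta$ in $N$ with ends on $S$, the path $c(r\beta)$ is homotopic in $B^+$, rel endpoints, to a path $r'\beta$ in $M'$.*

*Proof.* A lift $\widetilde X\to\widetilde Z'$ of $c$ identifies the preimages of $N$ in the two universal covers. Let $T$ and $T'$ be the trees dual to the preimage of $S$ in $\widetilde X$ and in $\widetilde Z'$. Fix a lift $\widetilde M\subset\widetilde X$ of $M$. By Lemma 4.2 it is simply connected, with stabilizer $G=\pi_1M$.

For each lift $\nu$ of a component of $N$, let $e_\nu$ be the boundary component of $\nu$ that points toward $\widetilde M$ in $T$. Any other boundary component $e$ of $\nu$ lies on a different lift of $M$. By Lemma 4.2, its stabilizer in $G$ is trivial. We can therefore choose, $G$-equivariantly, a path in $\nu$ from $e_\nu$ to each such $e$.

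Form a space $Y$ from the full preimage of $BM'$ in $\widetilde Z'$ by attaching one abstract edge for each chosen path. It has a $G$-map to $\widetilde Z'$. Collapsing each component of the preimage of $BM'$ in $Y$ gives the tree obtained from $T'$ by contracting all the edges $e_\nu$. So $Y$ is contractible. Also, $G$ acts freely on the edges of this tree.

The inclusion $\partial\widetilde M\subset Y$ therefore extends to a $G$-map $\widetilde M\to Y$. As $\widetilde Z'$ is contractible, the induced map $M\to Z'$ is homotopic to $c$ rel $S$. Since $M$ is compact, only finitely many orbits of edges are used. Put their images in $N$ in general position and call the union $\alpha$. This proves (1).

The subgroup $\pi_1P_i\subset G$ also acts freely on the edges of the tree. Since $P_i$ is indecomposable, all components of $\partial\widetilde P_i$ map to one vertex. Hence a lift of $r\beta$ maps to a path in $Y$ with both ends in the same component of the preimage of $BM'$. This path can be deformed into that component using only the edges it crosses. Finally, any path in $BM'$ with ends on $S$ can be deformed into $M'$. ∎

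**Lemma 6.3.** *The manifold $M'$ is connected, and the composite*

$$\pi_1M'\to\pi_1V\cong\pi_1X\xrightarrow{\ r\ }\pi_1M$$

*is an isomorphism.*

*Proof.* Let $\Pi$ denote the fundamental groupoid with object set $S$. The path $r'\beta$ is unique up to homotopy in $M'$. So $r'$ is a homomorphism $\Pi N\to\Pi M'$, and it fixes the paths in $S$.

By van Kampen's theorem, imposing the relations $\beta=r\beta$ on $\Pi X$ gives $\Pi M$. Imposing the relations $\beta=r'\beta$ on $\Pi X'$ gives $\Pi M'$. The isomorphism $c:\Pi X\to\Pi X'$ carries the first set of relations to the second. It therefore induces an isomorphism $\Pi M\to\Pi M'$, whose inverse is the stated composite. ∎

*Proof of Theorem 6.1.* There are four steps.

*Step 1: replacing $N$ by $L$.* Make $c$ transverse to the points $p_i$. Each $c^{-1}(p_i)$ consists of one arc joining the two ends of $V$, together with some circles.

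We remove the circles by the standard argument from Hopf's degree theorem. Since $c$ is onto on fundamental groups, a circle can be joined to the arc by a path whose image is a null-homotopic loop. Removing the points $p_i$ does not change $\pi_1Z'$. So $c$ can be deformed near the path, without creating new preimages, until the path maps into a small disc about $p_i$. A further homotopy performs a framed band sum of the circle with the arc.

Now the preimage of a small disc $D_i$ about $p_i$ is a tube $D_i\times I$, on which $c$ is the projection. Remove these tubes and glue in $A^\circ\times I$, where $A^\circ$ is $A$ with $m$ open discs removed. We obtain an $s$-cobordism $V_1$ from $X_1'=M'\overline L$ to $X_1=M\overline L$, and a map

$$c_1:V_1\to Z_1=BM'\cup L .$$

This map is the inclusion on $X_1'$ and on $L\subset X_1$, and it agrees with $c$ on $M$. In particular it induces an isomorphism of fundamental groups. Hence the two copies of $L$ induce conjugate homomorphisms to $\pi_1V_1$.

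*Step 2: regluing.* With $U_1$ and $U_2$ as in (1), put

$$W=(V_1\cup_{X_1}U_1)\cup_LU_2,$$

where $U_2$ is attached along the copy of $L$ in $X_1'$. This is a cobordism rel $S$ from $M'$ to $M=M\times1$.

By Step 1 and van Kampen's theorem, $\pi_1W\cong\pi_1(M\times I)=G$, and $M\to W$ induces an isomorphism. Extend $r$ over $V_1$ using a deformation retraction to $X_1$, and let $g:M'\to M$ be its restriction. By Lemma 6.3, $g$ induces an isomorphism of fundamental groups. Therefore so does $M'\to W$.

From here on $C(\cdot)$ denotes cellular chains with $\mathbb ZG$ coefficients. The coefficient system on $V_1$ is induced by $r$, and $c_1$ transports it to $Z_1$. This identifies the systems on the two copies of $L$. We use the additivity and duality properties of Whitehead torsion [Mi]. The *fibre* of a chain map is its mapping cone shifted down by one degree.

*Step 3: $C(W,M')$ is simply equivalent to the mapping cone of $g$.* Let $i,i':C(L)\to C(V_1)$ be the inclusions through $X_1$ and $X_1'$ respectively. Let $j:C(M')\to C(V_1)$ be the inclusion. The map $c_1$ induces

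$$\kappa:C(V_1)\to C(Z_1,BM')=C(L,S).$$

Since $X_1'\to V_1$ is a homotopy equivalence, $j$ identifies $C(M')$ with the fibre of $\kappa$. Also $\kappa i=\kappa i'$. So there is a chain map $u:C(L)\to C(M')$ with

$$i\simeq i'+ju.\tag{5}$$

By Mayer–Vietoris, $C(W,M')$ is simply equivalent to the cone of

$$C(M')\oplus C(L)\to C(V_1\cup U_1)\oplus C(U_2),\qquad(x,y)\mapsto(jx+i'y,\,-y).$$

Precompose with the simple automorphism $(x,y)\mapsto(x+uy,y)$. By (5), this replaces $i'$ by $i$ up to chain homotopy. Gluing $U_2$ by $i$ restores $M\times I$. So the new cone is simply equivalent to the cone of

$$C(M')\to C\big(V_1\cup_{X_1}(M\times I)\big).$$

The map $r$ is a simple equivalence from the target to $C(M)$, and the composite is $g$.

*Step 4: $g$ is a simple equivalence.* Let $F$ be the fibre of the map

$$C(V_1)\to C(Z_1,B^+)=C(L,S\cup\alpha)$$

induced by $c_1$. By Lemma 6.2(1), $c_1$ sends both $M\cup\alpha\subset X_1$ and $M'\cup\alpha\subset X_1'$ into $B^+$. On both relative chain complexes it induces the identity of $C(L,S\cup\alpha)$. Since $V_1$ is an $s$-cobordism, we get simple equivalences

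$$C(M\cup\alpha)\longrightarrow F\longleftarrow C(M'\cup\alpha).\tag{6}$$

The map $c_1$ also sends $F$ to the fibre of $C(Z_1)\to C(Z_1,B^+)$, which is equivalent to $C(B^+)$. This map is compatible with (6). It is an isomorphism on $H_1$, because $B^+$ is obtained from $M'\cup\alpha$ by attaching cells of dimension at least 3.

For each arc $\alpha_l$ of $\alpha$, consider the loops

$$z_l=\alpha_l\cdot(r\alpha_l)^{-1}\subset M\cup\alpha,\qquad z_l'=\alpha_l\cdot(r'\alpha_l)^{-1}\subset M'\cup\alpha .$$

The first is trivial in $G$. By Lemma 6.2(2), the two have homotopic images in $B^+$. Lifting them along the same lift of $\alpha_l$, we obtain cycles that are homologous in $F$.

Let $E$ be the free $\mathbb ZG$-module on the arcs, placed in degree 1. The $z_l$ and the $z_l'$ define chain homotopic maps $E\to F$. Write $F/E$ for the mapping cone. These cycles also give simple isomorphisms

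$$C(M)\oplus E\cong C(M\cup\alpha),\qquad C(M')\oplus E\cong C(M'\cup\alpha).$$

By (6), both $C(M)\to F/E$ and $C(M')\to F/E$ are simple equivalences.

The composite $F\to C(V_1)\xrightarrow{r}C(M)$ is null-homotopic on $E$, since $H_1(M;\mathbb ZG)=0$. So it extends over $F/E$. The extension is a left inverse of $C(M)\to F/E$, and is therefore a simple equivalence. Its composite with $C(M')\to F/E$ is $g$. Hence $g$ is a simple equivalence.

By Steps 2–4, $M'\to W$ is a simple homotopy equivalence and $M\to W$ induces an isomorphism of fundamental groups. By duality, $W$ is an $s$-cobordism. ∎

*Proof of Theorems 2.1 and 2.2.* Each component of $M$ with boundary is split, by Lemma 3.1 or by hypothesis. Let $N$ be the disjoint union of hyperbolizations of all the resulting pieces $P_i$. We claim that the filling $N^\sharp$ of Theorem 5.1 detects $M$.

Suppose that $M'\overline N{}^\sharp\sim M\overline N{}^\sharp$. Then there is a marked $s$-cobordism from $M'\overline N$ to $M\overline N$. A component of it that misses $N$ is an $s$-cobordism between closed components of $M'$ and $M$. Every other component contains exactly one component of $M$, and has the same components of $N$ at its two ends. Theorem 6.1 applies to it. Hence $M'\sim M$.

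In the topological case the $P_i$, and hence $N^\sharp$, are still smooth. The rest of the argument uses only transversality to a point, surgery on circles and 2-spheres in 5-manifolds, and Whitehead torsion. All of these are available for topological manifolds [KS], [FQ]. ∎

## 7 Problems

**Problem 1.** Is there a singular vector supported in a single smooth $s$-cobordism class of 4-manifolds?

By Corollary 2.3, this is what remains of Problem 2 of [FKNSWW]. The vector in Remark 2.5 is a concrete test case.

**Problem 2.** Does Theorem 2.2 hold for every filling?

The difficulty is that a free splitting of the fundamental group need not be realized by a sphere in any cross-section when $d\ge5$.

**Problem 3.** Can the detecting cap be chosen so that $\pi_1(M\overline N)$ is residually finite whenever $\pi_1M$ is?

**Problem 4.** Is there a version of Theorem 2.1 for (4-manifold, surface) pairs?
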